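# Resonances in $h$-independent domains for almost every analytic potential.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the resonances of $-h^2\Delta+V(x)$ on $\mathbf R^n$ in complex domains that do not shrink as $h\to0$. For almost every analytic potential, a positive energy is trapping if and only if each of its small complex neighborhoods contains $\asymp h^{-n}$ resonances for all small $h$. Nothing is assumed about the dynamics. We also prove Weyl asymptotics with an error governed by a Poisson bracket, and deduce the density of the resonances generated by a closed hyperbolic trajectory in every dimension.

**Résumé.** Nous comptons les résonances de $-h^2\Delta+V(x)$ sur $\mathbf R^n$ dans des domaines complexes qui ne rétrécissent pas quand $h\to0$. Pour presque tout potentiel analytique, une énergie positive est captive si et seulement si chacun de ses petits voisinages complexes contient $\asymp h^{-n}$ résonances pour tout $h$ assez petit. Aucune hypothèse n'est faite sur la dynamique. Nous établissons aussi une asymptotique de Weyl dont le reste est gouverné par un crochet de Poisson, et nous en déduisons la densité des résonances engendrées par une trajectoire fermée hyperbolique en toute dimension.

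*Key words:* resonance, trapping, analytic, Weyl law. *MSC2020:* 35B34, 35P20, 35P25, 81Q20.

## 0. Introduction.

Our starting point is [Sj1], where Sjöstrand, building on his work with Melin [MeSj1], located all the resonances in an $h$-independent rectangle when $n=2$ and the trapped set is a single closed hyperbolic trajectory. The method uses a foliation by complex invariant tori, which is not available in higher dimension or for a general trapped set. Normal forms work in every dimension but only reach domains that shrink with $h$ ([GeSj], [KaKe]). Here we keep the domain fixed and allow every dimension and every trapped set. In exchange, we count the resonances instead of locating them, and we discard a null set of potentials.

For an analytic potential, Helffer and Sjöstrand [HeSj] proved that a non-trapping energy has a fixed neighborhood free of resonances. The converse question, whether trapping forces resonances, is the analytic semi-classical form of the Lax–Phillips problem. A fixed domain contains $O(h^{-n})$ resonances. Lower bounds of this order have been obtained from quasimodes ([TaZw], [St]), and from a trace formula near singularities of the distribution function of $V$ ([Sj4]). Closed trajectories, normally hyperbolic sets and homoclinic sets are known to give smaller numbers in thin strips ([Bo], [Dy], [BFRZ]). For a general trapped set there are upper bounds ([Sj2], [DyGa]), but we know of no earlier result that produces even one resonance. The generic and probabilistic results of [ChHi], [Cu], [Sj6] concern compactly supported potentials, whose resonances are present whether or not there is trapping.

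We add to an arbitrary analytic potential an arbitrarily small random analytic series, independent of $h$; see (1.3). The results below hold with probability one, for all positive energies at once, and no values of $h$ are excluded as $h\to0$. They thus hold for a prevalent set of analytic potentials, in the sense of [HuSaYo].

In section 3 we prove the converse of the theorem of [HeSj], with the optimal power of $h$. If $E_0$ is trapping, the number of resonances in the disc $D(E_0,\delta)$ satisfies, for every small $\delta>0$,
$$e^{-C/\delta}h^{-n}\le \mathcal N(D(E_0,\delta);h)\le Ch^{-n},\qquad 0<h<h(\delta).$$
The precise lower bound is the volume of the set of points that stay trapped during a time $C/\delta$. See Theorem 3.2.

Melin and Sjöstrand [MeSj2] bounded $\ln|\det(P-z)|$ from above by an integral over a complex deformation of phase space. In section 4 we show that this bound is attained, up to an error controlled by the Poisson bracket of the deformed symbol with its conjugate. This gives Weyl asymptotics in the complex plane (Theorem 4.1). In section 5 we apply them to a closed hyperbolic trajectory of period $T(E)$, with real non-resonant exponents $\mu_j(E)$, in any dimension. We find
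$$\mathcal N([a,b]-i[0,\delta];h)=\frac{\delta^{n-1}}{2\pi (n-1)!\,h^n}\Big(\int_a^b\frac{T(E)\,dE}{\mu_1(E)\cdots\mu_{n-1}(E)}+O(\delta^{1/6})\Big),\qquad 0<h<h(\delta).$$
If the exponents are rationally independent, the Birkhoff normal form gives the density up to an error $O(\delta^\infty)$. See Theorem 5.1.

Both results rest on Theorem 2.3. Away from the resonances, the continued resolvent is almost surely bounded by $e^{C/h}$ in a fixed complex domain, whereas the general bound is $\exp(Ch^{-n}\ln\frac1h)$. To prove it, we observe that the second derivatives of the log-determinant with respect to the potential test the square of the Green function. The use of complex symmetry with multiplicative perturbations comes from [Sj5], and that of fractional moments from [AiMo].

We do not know whether the null set is needed. We also do not prove that $h^n\mathcal N$ has a limit for fixed $\delta$.

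## 1. An effective Hamiltonian.

Fix $c_0\in\,]0,1/2]$ and let $\Sigma=\{x\in\mathbf C^n;\ |{\rm Im}\,x|<c_0\langle{\rm Re}\,x\rangle\}$. An *analytic potential* is a bounded holomorphic function $V$ on $\Sigma$ that is real on $\mathbf R^n$ and tends to $0$ at infinity in $\Sigma$. Put
$$P=-h^2\Delta+V(x),\qquad p(x,\xi)=\xi^2+V(x).\tag{1.1}$$
The trapped set $K(E)$ is the union of the bounded $H_p$-trajectories in $p^{-1}(E)$. If $I\subset\,]0,\infty[$ is compact, so is $K(I)=\bigcup_{E\in I}K(E)$, since $H_p(x\cdot\xi)\ge 1/C$ on $p^{-1}(I)$ for large $|x|$.

For $0<\theta\le c_0/2$, let
$$P_\theta=-e^{-2i\theta}h^2\Delta+V_\theta,\qquad V_\theta(x)=V(e^{i\theta}x).\tag{1.2}$$
By [AgCo], the spectrum of $P_\theta$ in $\mathbf H_\theta=\{z;\ {\rm Im}(e^{i\theta}z)>0\}$ is discrete and lies in ${\rm Im}\,z\le0$. Its points are the resonances of $P$. We write ${\rm Res}$ for the set of resonances, and $\mathcal N(\Omega;h)$ for their number in $\Omega$, with algebraic multiplicity.

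Let $V_0$ be any analytic potential, and let $\kappa>0$, $0<r\le1/4$. Our random potential is
$$V_\omega(x)=V_0(x)+\kappa\sum_{k\ge1}\sum_{\alpha\in\mathbf N^n}\omega_{k,\alpha}\,r^{k+|\alpha|}\,\frac{(\sqrt k\,x)^\alpha}{\sqrt{\alpha!}}\,e^{-kx^2},\tag{1.3}$$
where the $\omega_{k,\alpha}$ are independent and uniform on $[-1,1]$. On $\Sigma$ we have ${\rm Re}\,x^2\ge\frac35|x|^2-\frac25$, and always $|w^\alpha|/\sqrt{\alpha!}\le e^{|w|^2/2}$. Hence the $k$th term of (1.3) is $O(\kappa2^{-k}e^{-|x|^2/10})$, and $V_\omega$ is an analytic potential.

In this section and the next, $V=V_\omega$, and we fix $\theta$ and an open set $\Omega\Subset\mathbf H_\theta$. For $h\in[1/(k+1),1/k]$ we write
$$h^2=(1+2s/k)k^{-2},\qquad s\in[-1,0],$$
and use $1/k$ as the semi-classical parameter. Let $L$ be a large constant, to be chosen in Lemma 1.1. We freeze all the random variables except $\omega_\alpha:=\omega_{k,\alpha}$, $|\alpha|\le Lk$. Then $A=P_\theta-z$ is an affine function of $\lambda=(s,(\omega_\alpha))$, and $\partial_{\omega_\alpha}A$ is multiplication by
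$$\varphi_\alpha(x)=\kappa r^{k+|\alpha|}e^{i\theta|\alpha|}\frac{(\sqrt k\,x)^\alpha}{\sqrt{\alpha!}}\exp(-ke^{2i\theta}x^2).$$
We let $\lambda$ vary in the complex polydisc $|s|,|\omega_\alpha|\le\sqrt k$. All estimates are for large $k$, uniformly in $z\in\Omega$ and in the frozen variables. Transposes refer to the bilinear form $\int uv\,dx$, so that $A^t=A$.

Let $J:\mathbf C^d\to L^2$ be the isometry whose columns are the real Hermite eigenfunctions of $x^2+(k^{-1}D)^2$ with eigenvalues $\le K_0$. Here $K_0$ is a large constant and $d=O(k^n)$. Put $\|u\|_1^2=\|u\|^2+\|k^{-1}Du\|^2$. Since $V_\theta\to0$ at infinity, there is a cutoff $\chi\in C_0^\infty(\mathbf R^n;[0,1])$ such that
$$-{\rm Im}\,e^{i\theta}(Au|u)\ge2c\|u\|_1^2-C\|\chi u\|^2 .$$
We have $\|(1-JJ^t)\chi^2u\|\le CK_0^{-1/2}\|u\|_1$, and therefore
$$\|\chi u\|^2\le\|u\|\,|J^tu|+CK_0^{-1/2}\|u\|_1^2.$$
Take $K_0$ and then $C_0$ large, and put $b=-iC_0e^{-i\theta}$. Then $\widetilde A=A+bJJ^t$ is coercive, so its inverse is uniformly bounded from $L^2$ to the semi-classical space $H^2$.

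Define
$$E_+=\widetilde A^{-1}J,\qquad E_{-+}=1-bJ^tE_+ .$$
The $d\times d$ matrix $E_{-+}$ is symmetric, bounded, and holomorphic in $(z,\lambda)$. The zeros of its determinant are the resonances, with their multiplicities. Direct computation gives
$$AE_+=JE_{-+},\qquad A^{-1}=\widetilde A^{-1}+bE_+E_{-+}^{-1}E_+^t,\qquad \partial_\lambda E_{-+}=bE_+^t(\partial_\lambda A)E_+ .\tag{1.4}$$
From $|v|^2=(E_+v|\widetilde A^*Jv)$ we get
$$|v|/C\le\|E_+v\|\le C|v|.\tag{1.5}$$

We may take the same $b$ and $J$ on a whole half-plane ${\rm Im}(e^{i\theta}z)>c$ containing $\overline\Omega$. There $|\det E_{-+}|\le C^d$, and $\|E_{-+}-1\|\le1/2$ when ${\rm Im}(e^{i\theta}z)$ is large. By Jensen's formula and Harnack's inequality, $\det E_{-+}$ has $O(d)$ zeros in $\Omega$, and $\ln|\det E_{-+}|=O(d)$ in $L^2(\Omega)$. Cramer's rule then gives the familiar bounds
$$\mathcal N(\Omega;h)=O(h^{-n}),\qquad \big\|\ln_+\|(P_\theta-z)^{-1}\|\,\big\|_{L^2(\Omega)}=O(h^{-n}).\tag{1.6}$$

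Now let the $\omega_\alpha$ lie in $[-1,1]$, and let $|s|\le2$, $|v|\le1$. The operator $A$ is elliptic outside a compact subset of phase space, and $AE_+v$ lies in the range of $J$. The usual parametrix construction shows that $u=E_+v$ satisfies
$$u=\chi_0^w(x,k^{-1}D)u+O(k^{-\infty})\quad\text{in every Sobolev space},\tag{1.7}$$
with a fixed $\chi_0\in C_0^\infty(\mathbf R^{2n})$ independent of $L$. In particular, the derivatives of $u$ are polynomially bounded in $k$, and $u$ is concentrated in a fixed ball. The next lemma says that the $\varphi_\alpha$ detect products of two such functions.

**Lemma 1.1.** *Let $\Pi$ be the orthogonal projection onto the span of the $\varphi_\alpha$, $|\alpha|\le Lk$. If $L$ is large enough, then*
$$\|(1-\Pi)\overline{uu'}\|=O(k^{-\infty})\tag{1.8}$$
*for all $u,u'$ as in (1.7), possibly with different $s$ and $z$. Moreover, for $\rho$ in $L^2(\mathbf R^n)$, respectively $L^2(\mathbf R^{2n})$,*
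$$\|\Pi\bar\rho\|\le e^{Ck}\max_\alpha\Big|\int\rho\varphi_\alpha\Big|,\qquad \|(\Pi\otimes\Pi)\bar\rho\|\le e^{Ck}\max_{\alpha,\beta}\Big|\iint\rho\,\varphi_\alpha\otimes\varphi_\beta\Big|.\tag{1.9}$$

**Proof.** Write $e^{2i\theta}=a+ia'$, with $a>0$. The range of $\Pi$ consists of the polynomials of degree $\le Lk$ multiplied by $\exp(-ke^{2i\theta}x^2)$. It is a spectral subspace of the harmonic oscillator $(k^{-1}D+2a'x)^2+4a^2x^2$, and it contains the spectral subspace for $[0,4aL]$. The function $\overline{uu'}$ satisfies (1.7) with a larger fixed cutoff, so (1.8) follows from the functional calculus.

The normalized Hermite polynomial $He_j(w)/\sqrt{j!}$ is a combination of the $w^l/\sqrt{l!}$, $l\le j$, with coefficients of modulus $\le2^{j/2}$. Each element of the orthonormal Hermite basis of the range of $\Pi$ is therefore a combination of the $\varphi_\alpha$ with coefficients $O(e^{Ck})$. This gives (1.9). $\#$

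It is convenient to make the dependence on $\lambda$ algebraic. Let $M_0(\lambda)$ be the Taylor polynomial of $E_{-+}$ at $\lambda=0$ of total degree $k^2$. By Cauchy's inequalities along complex lines, $M_0-E_{-+}=O((3/\sqrt k)^{k^2})$ on the polydisc of radius $3$.

Among complex symmetric matrices, those of corank $\ge2$ form an algebraic set of codimension $\ge 2$, and $d\det\ne0$ at those of corank $1$. For fixed $\omega$, the map $(s,S)\mapsto M_0(s,\omega)+S$ is a submersion onto the symmetric matrices. By Sard's theorem, $s\mapsto\det(M_0(s,\omega)+S)$ has only simple zeros for almost every $S$. By Fubini's theorem, an arbitrarily small $S$ works for almost every real $\omega$. Taking $M=M_0+S$, we obtain:

**Proposition 1.2.** *For each $z\in\Omega$ and each value of the frozen variables, there is a symmetric matrix polynomial $M(\lambda)$ with the following properties. The difference $M-E_{-+}$ and its derivatives of order $\le2$ have norm $\le e^{-k^2}$ on the polydisc of radius $2$. The polynomial $f=\det M$ has degree at most $D=dk^2$. For almost every real $\omega$, all zeros of $f(\cdot,\omega)$ are simple.*

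## 2. Resolvent estimates.

We first bound $M^{-1}$ on average. Expectations and probabilities in the two lemmas refer to the variables that are not frozen, and $\partial_\alpha=\partial/\partial\omega_\alpha$.

**Lemma 2.1.** *There is a constant $C_1$ such that*
$$\mathbf E\int_{|s|\le2}\|M(s,\omega)^{-1}\|^{1/2}\,d^2s\le e^{C_1k}.$$

**Proof.** At a point where $f\ne0$, put $X=M^{-1}$. Then
$$\partial_\alpha\partial_\beta\ln f=-{\rm tr}(X\,\partial_\alpha M\,X\,\partial_\beta M)+{\rm tr}(X\,\partial_\alpha\partial_\beta M).$$
The operator $E_+XE_+^t$ has the symmetric kernel $F(x,y)=\sum X_{ij}u_i(x)u_j(y)$, where the $u_i$ are the columns of $E_+$. By (1.4) and Proposition 1.2,
$$\partial_\alpha\partial_\beta\ln f=-b^2\iint F(x,y)^2\varphi_\alpha(x)\varphi_\beta(y)\,dxdy+O\big(d\|X\|+de^{-k^2}\|X\|^2\big).\tag{2.1}$$

By (1.5), $\|F\|_{L^2}\ge\|X\|/C$. By (1.7), $F$ is concentrated in a fixed ball, up to $O(k^{-\infty})\|X\|$. Hence $\|F^2\|_{L^2}\ge\|X\|^2/C$. Expanding the square and using (1.8), we also have
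$$\|(1-\Pi\otimes\Pi)\overline{F^2}\|=O(k^{-\infty})\|X\|^2.$$
Now (1.9) and (2.1) give $\|X\|^2\le e^{Ck}(\max|\partial_\alpha\partial_\beta\ln f|+\|X\|)$. With a new constant,
$$\|X\|\le e^{Ck}\Big(1+\max_{\alpha,\beta}|\partial_\alpha\partial_\beta\ln f|^{1/2}\Big).\tag{2.2}$$

By polarization it suffices to estimate $\partial_\nu^2\ln f$, where $\partial_\nu=\partial_\alpha$ or $\partial_\alpha+\partial_\beta$. For almost every $s$, and on almost every line in the direction $\nu$, $f$ is a non-zero polynomial in the line parameter $t$, with at most $D$ roots $t_j$. There
$$|\partial_\nu^2\ln f|^{1/4}=\Big|\sum(t-t_j)^{-2}\Big|^{1/4}\le\sum|t-t_j|^{-1/2}.$$
Thus $\mathbf E|\partial_\nu^2\ln f|^{1/4}\le CD$. The number of directions is polynomial in $k$, so the lemma follows from (2.2). $\#$

Lemma 2.1 only controls most values of $h$. To reach all of them, we show that no value of $h$ is bad for two different $z$.

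**Lemma 2.2.** *There is a constant $C_2$ with the following property. Let $N$ be fixed, $k\ge k(N)$ and $0<\tau\le e^{-k}$. Let $z_1,z_2\in\Omega$ satisfy $|z_1-z_2|\ge k^{-N}$, and let $f_i=\det M_i$ be the corresponding polynomials. The probability that $f_1(\cdot,\omega)$ and $f_2(\cdot,\omega)$ have zeros $s_1,s_2$ with $|s_i|\le2$ and $|s_1-s_2|\le2\tau$ is at most $e^{C_2k}\tau$.*

**Proof.** Almost surely the zeros are simple, so locally they are analytic functions of $\omega$. We claim that, with $C$ independent of $N$,
$$\max_\alpha|\partial_\alpha(s_1-s_2)|\ge e^{-Ck}.\tag{2.3}$$

Let $v_i$ be a unit vector spanning the kernel of $M_i(s_i,\omega)$, and put $u_i=E_+v_i$. The adjugate of $M_i$ is a non-zero multiple of $v_iv_i^t$. By (1.4),
$$\beta_i\,\partial_\alpha s_i=-b\int\varphi_\alpha u_i^2\,dx+O(e^{-k^2}),\qquad \beta_i=v_i^t(\partial_sM_i)v_i,\quad 0<|\beta_i|\le C .$$
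Assume that $|\beta_1|\le|\beta_2|$, and put $\rho_1=u_1^2$, $\rho_2=(\beta_1/\beta_2)u_2^2$. Then
$$\beta_1\,\partial_\alpha(s_2-s_1)=b\int\varphi_\alpha(\rho_1-\rho_2)\,dx+O(e^{-k^2}).$$
By Lemma 1.1, (2.3) will follow if $\|\rho_1-\rho_2\|$ is bounded below by some power of $1/k$.

Put $\varepsilon=e^{-2i\theta}(1+2s_1/k)k^{-2}$. By (1.4), and since $|s_1-s_2|\le2e^{-k}$, we have $(-\varepsilon\Delta+V_\theta-z_i)u_i=O(k^{-\infty})$ in $L^\infty$ for $i=1,2$. Define
$$Q(\rho)=-\varepsilon(2\rho\Delta\rho-\nabla\rho\cdot\nabla\rho)+4V_\theta\rho^2.$$
For every function $u$,
$$Q(u^2)-4zu^4=4u^3(-\varepsilon\Delta+V_\theta-z)u.$$
Thus $Q(\rho_i)-4z_i\rho_i^2=O(k^{-\infty})$. Subtracting these two relations gives
$$|z_1-z_2|\,\|\rho_1\|_{L^\infty}^2\le k^C\|\rho_1-\rho_2\|_{C^2}+O(k^{-\infty}).$$
Here $\|\rho_1\|_{L^\infty}\ge1/C$, by (1.5) and (1.7). So $\|\rho_1-\rho_2\|_{C^2}$ is bounded below by a power of $1/k$. Interpolation with a high Sobolev norm gives the same for the $L^2$ norm, and (2.3) follows.

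Fix $\alpha$ and all the variables except $t=\omega_\alpha$. The triples $(s_1,s_2,t)\in\mathbf C^2\times\,]-1,1[$ for which each $s_i$ is a simple zero of $f_i$ form a real curve, on which $t$ is a local coordinate. Let $y$ be the real or the imaginary part of $s_1-s_2$. A point of the curve with $y=y_0$ and $dy/dt\ne0$ is a non-degenerate solution of the system $f_1=f_2=0$, $y=y_0$. This system has five real equations and five real unknowns. By Bézout's theorem it has at most $D^4$ non-degenerate solutions.

Changing variables from $t$ to $y$, we see that the part of the curve where $|y|\le2\tau$ and $|dy/dt|\ge e^{-Ck}/2$ projects onto a set of $t$ of length at most $8D^4e^{Ck}\tau$. In view of (2.3), it remains to sum over $\alpha$ and the two choices of $y$. $\#$

We now combine the lemmas. Fix $z_1,z_2$ as in Lemma 2.2, and put
$$\tau=e^{-(C_2+1)k},\qquad C_3=2(C_1+1)+4(C_2+1).$$
Outside an event of probability $3e^{-k}$, the event of Lemma 2.2 does not occur, and the integral in Lemma 2.1 is at most $e^{(C_1+1)k}$ for both $M_1$ and $M_2$.

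Away from the zeros of $f_i$, the function $\|M_i^{-1}\|^{1/2}$ is subharmonic in $s$. If $\|M_i(s_0,\omega)^{-1}\|\ge e^{C_3k}$ for some $s_0\in[-1,0]$, the mean value inequality therefore forces a zero of $f_i$ within distance $\tau$ of $s_0$. This cannot happen for both $i=1,2$ with the same $s_0$. On the other hand, $\|M^{-1}\|<e^{C_3k}$ implies $\|A^{-1}\|\le Ce^{C_3k}$, by Proposition 1.2 and (1.4).

Put
$$B(h)=\{z\in\Omega;\ \|(P_\theta-z)^{-1}\|>e^{(C_3+1)k}\},$$
with the resonances included. Integrating over the frozen variables as well, we have proved that
$$\mathbf P\big(\exists\,h\in[\tfrac1{k+1},\tfrac1k]\ \text{such that}\ z_1,z_2\in B(h)\big)\le3e^{-k}\quad\text{if }|z_1-z_2|\ge k^{-N}.$$

Integrate this over $(z_1,z_2)$, and apply Markov's inequality and the Borel–Cantelli lemma. Almost surely, for large $k$, the pairs with $|z_1-z_2|\ge k^{-N}$ for which such an $h$ exists form a set of measure $\le e^{-k/2}$. For every $h$ in the interval, the area of $B(h)$ then satisfies
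$$|B(h)|^2\le e^{-k/2}+\pi k^{-2N}|B(h)|.$$
Since $N$ is arbitrary and $C_3$ does not depend on it, $|B(h)|=O(h^\infty)$ almost surely.

Finally, let $z$ lie in a compact subset of $\Omega$, at distance $\ge h^N$ from ${\rm Res}$. The function $\ln\|(P_\theta-\cdot)^{-1}\|$ is subharmonic in $D(z,h^N/2)$. The mean value inequality and (1.6) give
$$\ln\|(P_\theta-z)^{-1}\|\le(C_3+1)k+Ch^{-2N-n}|B(h)|^{1/2}\le C/h .$$
Applying this to countably many $\theta$ and $\Omega$, we arrive at the main estimate.

**Theorem 2.3.** *For every $V_0,\kappa,r$ and almost every $\omega$, the potential $V_\omega$ has the following property. For each rational $\theta\in\,]0,c_0/2]$ and each $\Omega\Subset\mathbf H_\theta$, there is a constant $C$ such that for every $N$ and all $h<h(N)$,*
$$\|(P_\theta-z)^{-1}\|\le e^{C/h}\qquad\text{if }z\in\Omega,\ \ {\rm dist}(z,{\rm Res})\ge h^N.\tag{2.4}$$

We call an analytic potential *tame* if it has this property. The rest of the paper is deterministic.

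## 3. Trapping and resonances.

Let $V$ be tame. We shall expand the propagator in resonances, as in [BuZw], and then compare ranks. Thanks to (2.4), the expansion is valid at times independent of $h$, when the propagator still follows the classical flow.

Fix a compact interval $I\subset\,]0,\infty[$, and $R$ such that $K(I)\subset\{|\rho|<R-1\}$. Let $\Pi_R$ be the spectral projection of $x^2+(hD)^2$ for $[0,R^2]$, and let $(e_\beta)$ be the real Hermite basis of its range. By [AgCo], the matrix of $\Pi_R(P-z)^{-1}\Pi_R$, ${\rm Im}\,z>0$, has the meromorphic continuation
$$G_+(z)=J_\theta^t(P_\theta-z)^{-1}J_\theta ,$$
where $J_\theta$ has the columns $e^{in\theta/2}e_\beta(e^{i\theta}x)$. The bound on Hermite coefficients in the proof of Lemma 1.1 gives $\|J_\theta\|\le e^{C/h}$. Hence, for $z$ in a fixed complex neighborhood of $I$,
$$\|G_+(z)\|\le e^{C_4/h}\qquad\text{if }{\rm dist}(z,{\rm Res})\ge h^{n+1}.\tag{3.1}$$
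For ${\rm Im}\,z<0$ we have $\Pi_R(P-z)^{-1}\Pi_R=G_+(\bar z)^*$.

Let $[a,b]\subset I$, let $\delta>0$ be small, and put $\sigma=\delta^2/(C_4+1)$. Define
$$g(z)=e^{-itz/h}\chi_h(z),\qquad \chi_h(z)=(\pi\sigma h)^{-1/2}\int_a^be^{-(z-E)^2/\sigma h}\,dE .$$
On the real axis $0\le\chi_h\le1$, and $\chi_h\to1$ locally uniformly in $]a,b[$. In the complex plane,
$$h\ln|g(z)|\le t\,{\rm Im}\,z+\sigma^{-1}\big(({\rm Im}\,z)^2-{\rm dist}({\rm Re}\,z,[a,b])^2\big).\tag{3.2}$$

By (1.6) we can choose
$$a'\in[a-3\delta,a-2\delta],\qquad b'\in[b+2\delta,b+3\delta],\qquad \delta'\in[\delta/2,\delta],$$
so that the boundary of the rectangle $[a',b']+i[-\delta',\delta']$ stays at distance $\ge h^{n+1}$ from ${\rm Res}$. Let $t\ge4(C_4+1)/\delta$. By (3.2), $|g|\le e^{-(C_4+1)/h}$ on the lower half of this boundary, and also on $\mathbf R\setminus[a',b']$.

Write $\Pi_R\,(1_{[a',b']}g)(P)\,\Pi_R$ by Stone's formula, and move both integrals to the lower half of the boundary. The term with $G_+(\bar z)^*$ crosses no poles. The term with $G_+(z)$ crosses the resonances. By (3.1), the remaining integrals are $O(e^{-1/h})$. We have thus shown:

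**Proposition 3.1.** *For $t\ge4(C_4+1)/\delta$ and $h$ small,*
$$\Pi_R\,e^{-itP/h}\chi_h(P)\,\Pi_R=\sum_{z_j}J_\theta^t\,g(P_\theta)\pi_j\,J_\theta+O(e^{-1/h}).\tag{3.3}$$
*The sum is over the resonances $z_j\in[a',b']-i[0,\delta']$. Here $\pi_j$ is the spectral projection of $P_\theta$ at $z_j$, and $g(P_\theta)$ is taken on its range.*

Fix $t=4(C_4+1)/\delta$, and call $W$ the left hand side of (3.3). The sum has rank at most
$$\mathcal N:=\mathcal N([a-3\delta,b+3\delta]-i[0,\delta];h).$$
The singular values of $W$ are all $\le1$, only $O(h^{-n})$ of them are non-zero, and all but $\mathcal N$ of them are $O(e^{-1/h})$. Hence $\|W\|_{\rm HS}^2\le\mathcal N+o(1)$.

Let $\phi_\rho$ be the normalized Gaussian coherent state centered at $\rho\in\mathbf R^{2n}$. Then
$$\|W\|^2_{\rm HS}=(2\pi h)^{-n}\int\|W\phi_\rho\|^2d\rho.$$
Introduce the open set
$$\mathcal T(t)=\{\rho;\ a<p(\rho)<b,\ |\rho|<R,\ |\exp(tH_p)(\rho)|<R\}.$$
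For $\rho\in\mathcal T(t)$, the states $\Pi_R\phi_\rho$ and $\chi_h(P)\phi_\rho$ are both $\phi_\rho+o(1)$. By Egorov's theorem, $e^{-itP/h}\phi_\rho$ concentrates at $\exp(tH_p)(\rho)$. Thus $\|W\phi_\rho\|\to1$, and Fatou's lemma gives
$$\liminf_{h\to0}\,(2\pi h)^n\mathcal N\ge{\rm vol}\,\mathcal T(t).$$

Suppose that $K(E_0)\ne\emptyset$, with $E_0$ in the interior of $I$, and take $[a,b]=[E_0-\delta,E_0+\delta]$. The flow has Lipschitz constant at most $e^{Ct}$, so $\mathcal T(t)$ contains a ball of radius $e^{-C/\delta}$ around any point of $K(E_0)$. We replace $\delta$ by $\delta/8$ and recall (1.6). Together with the non-trapping theorem of [HeSj], which is part 1) below, this gives:

**Theorem 3.2.** *Let $V$ be tame, as is almost every $V_\omega$, and let $E_0>0$.*

1) *If $K(E_0)=\emptyset$, a fixed neighborhood of $E_0$ contains no resonances when $h$ is small.*

2) *If $K(E_0)\neq\emptyset$, there is a constant $C$ such that for every small $\delta>0$,*
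$$e^{-C/\delta}h^{-n}\le\mathcal N(D(E_0,\delta);h)\le Ch^{-n},\qquad0<h<h(\delta).$$

3) *For every compact interval $I\subset\,]0,\infty[$, there is a constant $C$ such that for $[a,b]\subset I$ and small $\delta>0$,*
$$\liminf_{h\to0}\,(2\pi h)^n\,\mathcal N([a-3\delta,b+3\delta]-i[0,\delta];h)\ge{\rm vol}\,\mathcal T(C/\delta)\ge{\rm vol}\,K(]a,b[).$$

## 4. Weyl asymptotics.

Let $V$ be tame and let $\theta$ be as in Theorem 2.3. We use the isometric FBI transform
$$Tu(x,\xi)=c_nh^{-3n/4}\int e^{i(x-y)\cdot\xi/h-(x-y)^2/2h}u(y)\,dy.$$
The function $e^{\xi^2/2h}Tu$ is holomorphic in $\zeta=x-i\xi$.

Call $\psi\in C_0^\infty(\mathbf R^{2n};\mathbf R)$ *admissible* if $|\nabla\psi|\le c_0/8$ and $\Phi=\xi^2/2-\psi$ is strictly plurisubharmonic in $\zeta$. To such a $\psi$ we attach the IR-manifold
$$\Lambda=\{(x-\psi'_x-i\psi'_\xi,\ \xi-\psi'_\xi+i\psi'_x);\ (x,\xi)\in\mathbf R^{2n}\}\subset\mathbf C^{2n}.\tag{4.1}$$
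In the complex canonical coordinates $(\zeta,\xi)$ on $\mathbf C^{2n}$, it is the graph $\xi=\frac2i\partial_\zeta\Phi$. We identify $\Lambda$ with $\mathbf R^{2n}$ by (4.1). Volumes and Poisson brackets refer to the real symplectic form of $\Lambda$. Let $q$ be the restriction to $\Lambda$ of $p_\theta(x,\xi)=e^{-2i\theta}\xi^2+V_\theta(x)$.

Put $\mathcal H=e^{\psi/h}TL^2$, and let $\Pi_\Phi$ be the orthogonal projection of $L^2(\mathbf R^{2n})$ onto $\mathcal H$. Let ${\rm Top}(a)=\Pi_\Phi\,a\,\Pi_\Phi$, and let $\mathcal P$ be $P_\theta$ transported to $\mathcal H$. Since $\psi$ is bounded, $\mathcal P$ satisfies (2.4) with a new constant.

We recall the calculus that we need. For $m\in S(\langle\xi\rangle^{-2})$,
$${\rm Top}(m)\,\mathcal P={\rm Top}(mq)+O(h)\tag{4.2}$$
in operator norm. For the potential this is [Mar, Theorem 3.5.1]. For the Laplacian, which acts as $(hD_\zeta)^2$ on holomorphic functions, it follows from two integrations by parts. Next, for $a,a'\in S(1)$,
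$${\rm Top}(a){\rm Top}(a')={\rm Top}(aa')+O(h),\qquad i[{\rm Top}(a),{\rm Top}(a')]=h\,{\rm Top}(\{a,a'\})+o(h).\tag{4.3}$$
If $a$ has compact support, then also
$$\|{\rm Top}(a)\|_{\rm tr}=O(h^{-n}),\qquad(2\pi h)^n\,{\rm tr}\,{\rm Top}(a){\rm Top}(a')\to\int_\Lambda aa'.\tag{4.4}$$
This is the Berezin–Toeplitz calculus; see [MaMa], and [BeBeSj] for the Bergman kernel asymptotics behind (4.4).

To verify (4.3) in the present class, put $Z_j=h\partial_{\bar\zeta_j}+\Phi'_{\bar\zeta_j}$, and solve $2\sum_l\Phi''_{\bar\zeta_j\zeta_l}c_l=\partial_{\bar\zeta_j}a$. For a unit vector $w\in\mathcal H$, the function $v=aw-\sum Z_l^*(c_lw)$ satisfies $Z_jv=O(h^{3/2})$. Hörmander's $L^2$ estimate then gives $(1-\Pi_\Phi)(aw)=\sum Z_l^*(c_lw)+O(h)$. Taking scalar products of two such expressions yields (4.3).

Fix an open set $\Omega\Subset\mathbf H_\theta$. Choose $\chi\in C_0^\infty(\mathbf R^{2n};[0,1])$ equal to $1$ on a large ball, and $b=-iC_0e^{-i\theta}$ with $C_0$ large. Then $\widetilde q=q+b\chi$ satisfies $|\widetilde q-z|\ge\langle\xi\rangle^2/C$ for $z\in\Omega$. The operator $\widetilde{\mathcal P}-z=\mathcal P+b\,{\rm Top}(\chi)-z$ has index $0$. By (4.2) and (4.3) it is invertible, with inverse ${\rm Top}((\widetilde q-z)^{-1})+O(h)$. Put
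$$S(z)=(\mathcal P-z)(\widetilde{\mathcal P}-z)^{-1}=1-b\,{\rm Top}(\chi)(\widetilde{\mathcal P}-z)^{-1},$$
$$u_h(z)=(2\pi h)^n\ln|\det S(z)|,\qquad u(z)=\int_\Lambda\ln\Big|\frac{q-z}{\widetilde q-z}\Big| .$$
In $\Omega$, the measure $\frac1{2\pi}\Delta u_h$ is $(2\pi h)^n$ times the counting measure of the resonances, and $\frac1{2\pi}\Delta u$ is the image of the volume under $q$. As in the proof of (1.6), $u_h$ is bounded in $L^2(\Omega)$. We want to compare $u_h$ with $u$.

Let $s_j(z)$ be the singular values of $S(z)$. For fixed $\alpha\in\,]0,1[$,
$$(2\pi h)^n\sum_j\ln\max(s_j,\alpha)\longrightarrow\int_\Lambda\ln\max\Big(\Big|\frac{q-z}{\widetilde q-z}\Big|,\alpha\Big),\tag{4.5}$$
boundedly in $z$. Indeed, (4.3) and (4.4) give the limit of $(2\pi h)^n\,{\rm tr}(S^*S-1)^l$ for each $l\ge1$. Since $\|S^*S-1\|_{\rm tr}=O(h^{-n})$, (4.5) follows by polynomial approximation.

This is the argument that gives the upper bound of [MeSj2]. For a lower bound we must count the small singular values. Let $n(z,s)$ be the largest dimension of a subspace on which $\|(\mathcal P-z)w\|\le s\|w\|$. For $s\le1/2$, the number of $s_j(z)\le s$ is at most $n(z,Cs)$.

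Let $U\subset\Omega$ be open, let $\mathcal K\subset U$ be compact, and take any
$$\epsilon>\sup_{q^{-1}(U)}|\{q,\bar q\}|.$$
We claim that for $s\le s(U,\mathcal K)$ and $h$ small,
$$\int_{\mathcal K}n(z,s)\,d^2z\le C(s^2+\epsilon h)(2\pi h)^{-n}\,{\rm vol}\,q^{-1}(U),\tag{4.6}$$
with $C$ independent of $U$, $\mathcal K$ and $\epsilon$.

To prove this, write ${\rm Top}(\chi q)=A_1+iA_2$ with $A_1,A_2$ self-adjoint. Choose $\chi_U\in C_0^\infty(q^{-1}(U);[0,1])$ equal to $1$ near $q^{-1}(\mathcal K)$. Let $z=z_1+iz_2\in\mathcal K$, and let $w$ be a unit vector with $\|(\mathcal P-z)w\|\le s$. Apply (4.2) with $m=(\chi q-z)/(q-z)$ and with $m=(1-\chi_U)/(q-z)$. We get
$$\|(A_1+iA_2-z)w\|\le C(s+h),\qquad\|(1-{\rm Top}(\chi_U))w\|\le C_{U,\mathcal K}(s+h).$$
Expand the square of the first norm. By (4.3) and the second inequality, the commutator term is at most $\epsilon h+s^2$ in modulus when $h$ is small. Hence
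$$\|(A_1-z_1)w\|^2+\|(A_2-z_2)w\|^2\le C(s^2+\epsilon h)=:(\ell/10)^2 .$$

Let $\pi_j$ be the spectral projection of $A_j$ for $[z_j-\ell,z_j+\ell]$. Each of $\pi_1$, $\pi_2$ and ${\rm Top}(\chi_U)$ moves $w$ by at most $1/10$. Therefore
$$n(z,s)\le4\|\pi_1{\rm Top}(\chi_U)\pi_2\|_{\rm HS}^2.$$
Since $\int\pi_j\,dz_j=2\ell$, the integral of the right hand side over $\mathbf C$ is $16\ell^2\|{\rm Top}(\chi_U)\|^2_{\rm HS}$. Now (4.6) follows from (4.4).

Let $B_h$ be the $h^{n+1}$-neighborhood of ${\rm Res}$. The area of $B_h\cap\Omega$ tends to $0$, so this set contributes $o(1)$ to the $L^1$ norm of $u_h$. Outside $B_h$, tameness and the identity $S^{-1}=1+b\,{\rm Top}(\chi)(\mathcal P-z)^{-1}$ give $s_j\ge e^{-C/h}$. Thus
$$0\le\sum_j\ln\max(s_j,\alpha)-\ln|\det S|\le\int_{e^{-C/h}}^\alpha n(z,Cs)\,\frac{ds}s .$$
By (4.6), the integral of the right hand side over $\mathcal K$ is at most
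$$C\Big(\alpha^2+\epsilon h\cdot\frac Ch\Big)(2\pi h)^{-n}\,{\rm vol}\,q^{-1}(U).$$
The factor $h$ from the commutator exactly compensates the exponent $C/h$ in (2.4). Using (4.5), we let first $h\to0$ and then $\alpha\to0$, and obtain
$$\limsup_{h\to0}\|u_h-u\|_{L^1(\mathcal K)}\le C\epsilon\,{\rm vol}\,q^{-1}(U).$$
Pairing this with the Laplacian of a test function proves:

**Theorem 4.1.** *Let $V$ be tame, let $\psi$ be admissible, and let $\Omega\Subset\mathbf H_\theta$ be open. There is a constant $C$ such that for every $f\in C_0^\infty(\Omega)$ and every open $U$ with ${\rm supp}\,\Delta f\subset U\subset\Omega$,*
$$\limsup_{h\to0}\Big|(2\pi h)^n\sum_{z\in{\rm Res}}f(z)-\int_\Lambda f(q)\Big|\le C\|\Delta f\|_{L^\infty}\,{\rm vol}\,q^{-1}(U)\,\sup_{q^{-1}(U)}|\{q,\bar q\}| .$$
*In particular, if $\{q,\bar q\}=0$ on $q^{-1}(U)$, the resonances in $U$ obey the Weyl law of $q$.*

## 5. Closed hyperbolic trajectories.

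Let $n\ge2$ and $E_0>0$. Assume that $K(E_0)$ is a closed trajectory $\gamma$ whose linearized Poincaré map has real eigenvalues $\lambda_j^{\pm1}$, with $|\lambda_j|>1$ for $1\le j\le n-1$. Assume also, for some $m\ge4$, that
$$\sum k_j\ln|\lambda_j|\ne0\qquad\text{for }k\in\mathbf Z^{n-1},\ 0<\sum|k_j|\le m.\tag{5.1}$$
These conditions are open. If $V_0$ satisfies them, so does every $V_\omega$ when $\kappa$ is small.

For $E$ near $E_0$, $K(E)$ is a closed trajectory, with period $T(E)$ and exponents $\mu_j(E)=\ln|\lambda_j(E)|/T(E)$. Let $\Gamma$ be the union of these trajectories. We use the Birkhoff normal form (see [Ze], and [Sj1, section 1], whose homological equations are solvable in any dimension under (5.1)). It provides analytic symplectic coordinates $(t,\tau,y,\eta)$ near $\gamma$, with $t\in\mathbf R/2\pi\mathbf Z$ and $\Gamma=\{y=\eta=0\}$, in which
$$p=F(\tau,y_1\eta_1,\dots,y_{n-1}\eta_{n-1})+O(|(y,\eta)|^{m+1}).\tag{5.2}$$
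The function $F(\tau,\iota)$ is a polynomial in $\iota$, and
$$F(\tau,\iota)=E(\tau)+\sum\mu_j\iota_j+O(\iota^2),\qquad E(0)=E_0,\quad E'=2\pi/T .$$
If $\lambda_j<0$, the pair $(y_j,\eta_j)$ changes sign after one turn. All our constructions are invariant under this change.

We shall build an admissible weight for which $q$ is a function of the actions, up to the remainder in (5.2). The idea of passing from a small deformation to a rotation by $\pi/4$ near the trapped set is that of [KaKe] and [Sj1]. We carry it out with the single transform $T$ of section 4.

*The local manifolds.* Let $G_0=\frac12(cy^2-c^{-1}\eta^2)$, with $c>0$ to be chosen. For $0\le\vartheta\le\pi/4$, let $\Lambda^\vartheta$ be the image under $\exp(i\vartheta H_{G_0})$ of a real neighborhood of $\gamma$. Each $\Lambda^\vartheta$ contains $\Gamma$. In terms of the real parameters, $y_j\eta_j$ becomes
$$y_j\eta_j\cos2\vartheta-i\iota_j\sin2\vartheta,\qquad\iota_j=\tfrac12(cy_j^2+c^{-1}\eta_j^2).$$
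Consequently, near $\Gamma$,
$${\rm Im}\,p\le-\vartheta|\iota|/C\quad\text{on }\Lambda^\vartheta,\qquad\qquad p=F(\tau,-i\iota)+O(|\iota|^{(m+1)/2})\quad\text{on }\Lambda^{\pi/4}.\tag{5.3}$$

Let $\sigma$ be the symplectic form, and let $v\mapsto v^\dagger$ be conjugation with respect to the tangent space of an IR-manifold. Recall from [Sj3] that the manifold is locally a graph $\xi=\frac2i\partial_\zeta\Phi$, with $\Phi$ strictly plurisubharmonic, when $\frac1i\sigma(v,v^\dagger)$ is negative definite on the fiber $\{d\zeta=0\}$.

Call this form $Q_\vartheta$ for $\Lambda^\vartheta$ at a point of $\gamma$. On the $(y,\eta)$ components, $v^\dagger=(\cos2\vartheta+i\sin2\vartheta\,H_{G_0})\bar v$. This gives
$$Q_\vartheta(v)=Q_0(v)-2(1-\cos2\vartheta)\,{\rm Im}(\eta\cdot\bar y)+\sin2\vartheta\,(c|y|^2-c^{-1}|\eta|^2)\le Q_0(v)+2c|y|^2,$$
where we used $1-\cos2\vartheta\le\sin2\vartheta$. Since $Q_0$ is negative definite on the fiber, so is every $Q_\vartheta$ when $c$ is small. We fix such a $c$.

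We have $p_\theta=p\circ\kappa_\theta$, where $\kappa_\theta(x,\xi)=(e^{i\theta}x,e^{-i\theta}\xi)$. For small $\theta$, the negativity persists for the manifolds $\kappa_\theta^{-1}\Lambda^\vartheta$. Near $\Gamma'=\zeta(\kappa_\theta^{-1}\Gamma)$, they are therefore graphs with strictly plurisubharmonic weights $\Phi^\vartheta$. These weights are single-valued, because the action of $\gamma$ is real. All the manifolds contain $\kappa_\theta^{-1}\Gamma$, so we can normalize the weights to agree to first order along $\Gamma'$. Then
$$\partial_\vartheta\Phi^\vartheta=O(\varrho^2),\qquad \varrho={\rm dist}(\zeta,\Gamma').\tag{5.4}$$

*A small global deformation.* Let $I$ be a small compact interval around $E_0$, and let $\mathcal U$ be a small neighborhood of $K(I)$. There is a smooth function, equal to $x\cdot\xi$ outside a compact set and to $0$ near $K(I)$, whose derivative along $H_p$ is non-negative on $p^{-1}(I)$ and positive on $p^{-1}(I)\setminus\mathcal U$. This is the usual escape function construction of [GeSj]. One multiplies $x\cdot\xi$ by an increasing cutoff in $|x|$, and adds the integrals of finitely many bump functions along escaping half-trajectories, cut off slowly at infinity.

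Adding a small multiple of a truncation of $G_0$, we get $G=x\cdot\xi+g$, with $g\in C_0^\infty$, such that
$$G=c_1G_0\ \text{ near }K(I),\quad c_1>0,\qquad\qquad H_pG>0\ \text{ on }p^{-1}(I)\setminus\Gamma .$$
Comparing with (4.1), we see that $\psi^\theta:=\xi^2/2-\Phi^{c_1\theta}$ equals $-\theta g+O(\theta^2)$ in $C^\infty$ near $K(I)$, after adding a constant to all the $\Phi^\vartheta$. Let $\chi_1$ be a cutoff with small support, equal to $1$ near $K(I)$. For small $\theta$,
$$\psi_0=\chi_1\psi^\theta-(1-\chi_1)\theta g$$
is admissible. Its symbol $q_0$ satisfies
$${\rm Re}\,q_0=p+O(\theta)\langle\xi\rangle^2,\qquad{\rm Im}\,q_0=-\theta H_pG+O(\theta^2)\langle\xi\rangle^2 .$$

Let $I'$ be a compact interval around $E_0$, contained in the interior of $I$. Use these formulas outside the interior of $\{\chi_1=1\}$, and (5.3) inside it. We find that ${\rm Im}\,q_0\le-\min(\varrho^2,1)/C_\theta$ wherever ${\rm Re}\,q_0\in I'$. We now fix such a small rational $\theta$.

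*Interpolation.* Let $\chi_2$ be a cutoff supported in the interior of $\{\chi_1=1\}$, and equal to $1$ near the part of $\Gamma'$ with energies in $I'$. Let $\chi_3\in C^\infty(\mathbf R;[0,1])$ be equal to $1$ on $]-\infty,-2]$ and to $0$ on $[-1,\infty[$. For small $\nu>0$, put
$$\vartheta(\zeta)=c_1\theta+(\pi/4-c_1\theta)\,\chi_2(\zeta)\,\chi_3(\nu\ln\varrho),\qquad\Phi(\zeta)=\Phi^{\vartheta(\zeta)}(\zeta),$$
and let $\Phi=\xi^2/2-\psi_0$ away from the support of the last term in $\vartheta$. The weight is modified only where $\varrho\le e^{-1/\nu}$.

We have $\nabla\vartheta=O(\nu/\varrho)$ and $\nabla^2\vartheta=O(\nu/\varrho^2)$. By (5.4), the Hessian of $\Phi$ differs by $O(\nu)$ from that of $\Phi^\vartheta$ with $\vartheta$ frozen. The gradient of the weight is modified by $O(\varrho)$. So $\psi=\xi^2/2-\Phi$ is admissible when $\nu$ is small.

In the modified region, ${\rm Re}\,q\in I'$ implies that $\chi_2=1$ nearby. Write $p_\theta$ in the coordinates $(\zeta,\xi)$, and let $q^\vartheta$ be the symbol attached to $\Phi^\vartheta$ with $\vartheta$ frozen. Taylor's formula gives
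$${\rm Im}\,q={\rm Im}\,q^\vartheta-(\partial_\vartheta\Phi^\vartheta)\,X\vartheta+O(\nu^2\varrho^2),\qquad X=2\,{\rm Re}(\partial_\xi p_\theta\cdot\partial_\zeta).$$
Along $\Gamma'$, the vector field $X$ is the projection of the Hamilton field, so it is tangent to $\Gamma'$. Hence $X\ln\varrho=O(1)$ and $X\vartheta=O(\nu)$. By (5.3) and (5.4), we conclude that ${\rm Im}\,q\le-\varrho^2/C_\theta$ there, once $\nu$ is small enough. We fix $\nu$.

*Conclusion.* Let $\epsilon_0>0$ be small, and put
$$U_\delta=\{z;\ |{\rm Re}\,z-E_0|<\epsilon_0,\ |{\rm Im}\,z|<\delta\}.$$
For small $\delta$, the set $q^{-1}(U_\delta)$ lies in the region where $\vartheta=\pi/4$, and $|\iota|=O(\delta)$ on it. There $(t,\tau,y,\eta)$ are real symplectic coordinates on $\Lambda$, and $q$ is given by the second formula in (5.3). Functions of $(\tau,\iota)$ Poisson commute. Therefore
$${\rm vol}\,q^{-1}(U_\delta)=O(\delta^{n-1}),\qquad\{q,\bar q\}=O(\delta^{(m+1)/2})\ \text{ on }q^{-1}(U_\delta).$$
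The image of the volume under $(\tau,\iota)$ is $(2\pi)^nd\tau\,d\iota$. We apply Theorem 4.1 and replace $q$ by $F(\tau,-i\iota)$. This gives (5.5) below.

To count the resonances in $[a,b]-i[0,\delta]$, recall that there are none in ${\rm Im}\,z>0$. We may therefore bound the count from above and below by sums of test functions $f$ that vary on the scale $\delta^{7/6}$. Since $m\ge4$, the error in (5.5) is $O(\delta^{n-1+5/2-7/3})=O(\delta^{n-1+1/6})$. The boundary layer contributes an error of the same size. Finally, $d\tau=T\,dE/2\pi$, and the simplex $\sum\mu_j\iota_j\le\delta$ has volume $\delta^{n-1}/((n-1)!\prod\mu_j)$. We have proved:

**Theorem 5.1.** *Let $V$ be tame. Assume that $K(E_0)$ is a closed hyperbolic trajectory with real multipliers satisfying (5.1), with $m\ge4$. There are $\epsilon_0,\delta_0,C>0$ such that for $0<\delta\le\delta_0$ and $f\in C_0^\infty(U_\delta)$,*
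$$\limsup_{h\to0}\Big|h^n\sum_{z\in{\rm Res}}f(z)-\iint f(F(\tau,-i\iota))\,d\tau\,d\iota\Big|\le C\,\delta^{\,n-1+(m+1)/2}\,\|f\|_{C^2}.\tag{5.5}$$
*The integral is over a fixed small neighborhood of $0$ in $\mathbf R\times[0,\infty[^{n-1}$. For $[a,b]\subset\,]E_0-\epsilon_0,E_0+\epsilon_0[$, we have, as $\delta\to0$,*
$$\limsup_{h\to0}\Big|h^n\mathcal N([a,b]-i[0,\delta];h)-\frac{\delta^{n-1}}{2\pi(n-1)!}\int_a^b\frac{T(E)\,dE}{\mu_1(E)\cdots\mu_{n-1}(E)}\Big|=O(\delta^{\,n-1+1/6}).$$

The integral in (5.5) is the limiting density of the Bohr–Sommerfeld points $F(hk,-ih(\ell+\frac12))$, $k\in\mathbf Z$, $\ell\in\mathbf N^{n-1}$. For $n=2$ it agrees with the lattice found in [Sj1].

## References.

[AgCo] J. Aguilar, J.-M. Combes, *A class of analytic perturbations for one-body Schrödinger Hamiltonians,* Comm. Math. Phys. 22 (1971), 269–279.

[AiMo] M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation,* Comm. Math. Phys. 157 (1993), 245–278.

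[BeBeSj] R. Berman, B. Berndtsson, J. Sjöstrand, *A direct approach to Bergman kernel asymptotics for positive line bundles,* Ark. Mat. 46 (2008), 197–217.

[Bo] J.-F. Bony, *Minoration du nombre de résonances engendrées par une trajectoire fermée,* Comm. PDE 27 (2002), 1021–1078.

[BFRZ] J.-F. Bony, S. Fujiié, T. Ramond, M. Zerzeri, *Resonances for homoclinic trapped sets,* Astérisque 405 (2018).

[BuZw] N. Burq, M. Zworski, *Resonance expansions in semi-classical propagation,* Comm. Math. Phys. 223 (2001), 1–12.

[ChHi] T. Christiansen, P. Hislop, *The resonance counting function for Schrödinger operators with generic potentials,* Math. Res. Lett. 12 (2005), 821–826.

[Cu] T. Cunningham, *Schrödinger operators with generic potentials achieve maximal resonance density,* arXiv:2606.09358.

[Dy] S. Dyatlov, *Resonance projectors and asymptotics for $r$-normally hyperbolic trapped sets,* J. Amer. Math. Soc. 28 (2015), 311–381.

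[DyGa] S. Dyatlov, J. Galkowski, *Fractal Weyl laws and wave decay for general trapping,* Nonlinearity 30 (2017), 4301–4343.

[GeSj] C. Gérard, J. Sjöstrand, *Semiclassical resonances generated by a closed trajectory of hyperbolic type,* Comm. Math. Phys. 108 (1987), 391–421.

[HeSj] B. Helffer, J. Sjöstrand, *Résonances en limite semi-classique,* Mém. Soc. Math. France 24/25 (1986).

[HuSaYo] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces,* Bull. Amer. Math. Soc. 27 (1992), 217–238.

[KaKe] N. Kaidi, Ph. Kerdelhué, *Forme normale de Birkhoff et résonances,* Asymptot. Anal. 23 (2000), 1–21.

[MaMa] X. Ma, G. Marinescu, *Holomorphic Morse inequalities and Bergman kernels,* Progr. Math. 254, Birkhäuser, 2007.

[Mar] A. Martinez, *An introduction to semiclassical and microlocal analysis,* Universitext, Springer, 2002.

[MeSj1] A. Melin, J. Sjöstrand, *Bohr–Sommerfeld quantization condition for non-selfadjoint operators in dimension 2,* Astérisque 284 (2003), 181–244.

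[MeSj2] A. Melin, J. Sjöstrand, *Determinants of pseudodifferential operators and complex deformations of phase space,* Methods Appl. Anal. 9 (2002), 177–237.

[Sj1] J. Sjöstrand, *Resonances associated to a closed hyperbolic trajectory in dimension 2,* Asymptot. Anal. 36 (2003), 93–113.

[Sj2] J. Sjöstrand, *Geometric bounds on the density of resonances for semiclassical problems,* Duke Math. J. 60 (1990), 1–57.

[Sj3] J. Sjöstrand, *Singularités analytiques microlocales,* Astérisque 95 (1982).

[Sj4] J. Sjöstrand, *A trace formula for resonances and application to semi-classical Schrödinger operators,* Séminaire EDP, École Polytechnique, 1996–97.

[Sj5] J. Sjöstrand, *Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations,* Ann. Fac. Sci. Toulouse Math. 18 (2009), 739–795.

[Sj6] J. Sjöstrand, *Weyl law for semi-classical resonances with randomly perturbed potentials,* Mém. Soc. Math. France 136 (2014).

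[St] P. Stefanov, *Quasimodes and resonances: sharp lower bounds,* Duke Math. J. 99 (1999), 75–92.

[TaZw] S.-H. Tang, M. Zworski, *From quasimodes to resonances,* Math. Res. Lett. 5 (1998), 261–272.

[Ze] S. Zelditch, *Wave invariants for non-degenerate closed geodesics,* Geom. Funct. Anal. 8 (1998), 179–217.
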